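\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Optimal Weyl-type bounds for Steklov eigenvalues of Lipschitz domains}
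\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf Abstract:}
For every bounded Lipschitz domain in $\R^{N+1}$ we estimate the difference between the $j$-th Steklov eigenvalue and the square root of the $j$-th Laplacian eigenvalue of the boundary by the mean oscillation of the unit normal at the scale of one wavelength. The difference is bounded whenever the boundary has finite total curvature. This extends a theorem of Provenzano and Stubbe, with the mean of the curvature in place of its maximum. The estimate is optimal in every dimension and for every modulus of oscillation. The proof counts eigenvalues by cutting and pasting in frequency space, and gives Weyl's law with the same remainder for both spectra.

\section{Introduction.}

Let $\Omega\subset\R^{N+1}$, $N\ge1$, be a bounded Lipschitz domain with boundary $\Sigma$ and outer unit normal $\nu$. The Steklov problem
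\begin{equation}
\begin{cases}
\Delta u=0,&\text{in }\Omega,\\
\frac{\partial u}{\partial\nu}=\sigma u,&\text{on }\Sigma,
\end{cases}
\end{equation}
has eigenvalues $0=\sigma_0<\sigma_1\le\cdots$; see the survey \cite{GP}. The Laplace--Beltrami operator of $\Sigma$, defined by the Dirichlet form of the induced metric, has eigenvalues $0=\lambda_0\le\lambda_1\le\cdots$. Both $\sigma_j$ and $\sqrt{\lambda_j}$ are asymptotic to
\begin{equation}
\mu_j:=2\pi\Big(\frac{j}{B_N|\Sigma|}\Big)^{1/N},
\end{equation}
where $B_N$ is the volume of the unit ball of $\R^N$. For the Steklov eigenvalues of a general Lipschitz domain this was proved, without a remainder estimate, by Karpukhin, Lagac\'e and Polterovich \cite{KLP} for $N=1$ and by Rozenblum \cite{Roz} for all $N$.

For connected $\Sigma$ of class $C^2$, Provenzano and Stubbe \cite{PS} proved that
\begin{equation}\label{PS}
|\sigma_j-\sqrt{\lambda_j}|\le\frac1{\bar h}+\max_\Sigma\sum_{i=1}^N|\kappa_i|\qquad\text{for all }j.
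\end{equation}
Here $\kappa_i$ are the principal curvatures and $\bar h$ is the maximal width of an inner tubular neighborhood of $\Sigma$. Their proof uses a Pohozaev-type identity, an approach found also in a manuscript of H\"ormander \cite{Hor}. The comparison was extended to Riemannian manifolds in \cite{Xiong,CGH}, and to $C^{1,1}$ boundaries by Girouard, Karpukhin, Levitin and Polterovich \cite{GKLP}. The latter authors also obtain $\sigma_j=\mu_j+O(1)$ for boundaries of class $C^{2,\alpha}$, or $C^{1,1}$ if $N=1$, and ask how far the planar hypothesis can be relaxed. The identity requires a Lipschitz extension of $\nu$, so this method stops at $C^{1,1}$. Below that class, precise asymptotics are known for particular piecewise smooth domains: curvilinear polygons \cite{LPPS,GMW}, cuboids \cite{GLPS}, the regular tetrahedron \cite{Park}, and domains with smooth edges \cite{Ivrii}.

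We treat all Lipschitz domains. Let $M\ge1$ and $r>0$. We say that $\Omega$ has \emph{character} $(M,r)$ if for each $y\in\Sigma$ there are Cartesian coordinates $(x,x_{N+1})$ centered at $y$ and an $M$-Lipschitz function $f$ on $\{|x|<r\}$, $f(0)=0$, whose graph is a relatively open subset of $\Sigma$ and for which
\[
\{|x|<r,\ f(x)<x_{N+1}<f(x)+r\}\subset\Omega .
\]
Every bounded Lipschitz domain has some character. Let $d$ be the geodesic distance on $\Sigma$ and $\cB_h(y)$ its balls. The \emph{mean oscillation of the normal} is
\begin{equation}
\omega(h):=\fint_\Sigma\fint_{\cB_h(y)}|\nu(y)-\nu(y')|\,dy'\,dy .
\end{equation}
We always have $\omega\le2$, and $\omega(h)\to0$ as $h\to0$. We say that $\Sigma$ has \emph{finite total curvature} if $\nu$ is of bounded variation, and we write $|D\nu|(\Sigma)$ for its variation. Our main result is the following.

\begin{theorem}\label{main}
Let $\Omega\subset\R^{N+1}$ be a bounded Lipschitz domain of character $(M,r)$. There is a constant $C$, depending only on $N$ and $M$, such that for all $j\ge1$
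\begin{equation}\label{main1}
|\sigma_j-\mu_j|+|\sqrt{\lambda_j}-\mu_j|\le C\Big(\frac1r+\mu_j\,\omega\Big(\frac1{\mu_j}\Big)\Big).
\end{equation}
In particular, if $\Sigma$ has finite total curvature, then
\begin{equation}\label{main2}
|\sigma_j-\sqrt{\lambda_j}|\le|\sigma_j-\mu_j|+|\sqrt{\lambda_j}-\mu_j|\le C\Big(\frac1r+\frac{|D\nu|(\Sigma)}{|\Sigma|}\Big).
\end{equation}
\end{theorem}

Inequality \eqref{main2} contains \eqref{PS} up to a factor depending only on $N$. It also applies to Lipschitz polyhedra, to convex domains, and to Lipschitz graphs of class $W^{2,1}$ (Section \ref{sec:ex}). It bounds each eigenvalue from both sides with the exact Weyl constant, as asked for in the introduction of \cite{PS}.

One might hope that the difference is bounded for every Lipschitz domain. It is not, and the rate in \eqref{main1} is the right one.

\begin{theorem}\label{sharp}
Let $N\ge1$. Let $\varpi$ be a continuous, concave, increasing function on $[0,\infty)$ with $\varpi(0)=0$ and $\varpi(h)/h\to\infty$ as $h\to0$. There is a bounded Lipschitz domain $\Omega\subset\R^{N+1}$, whose boundary is isometric to that of a convex domain, such that $\omega\le C\varpi$ and
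\[
\limsup_{j\to\infty}\frac{\sqrt{\lambda_j}-\sigma_j}{\mu_j\,\varpi(1/\mu_j)}>0 .
\]
In particular $\sqrt{\lambda_j}-\sigma_j$ is unbounded.
\end{theorem}

Thus $\omega(h)=O(h)$, which holds when the total curvature is finite, is the weakest condition of the form $\omega=O(\varpi)$ that forces a bounded difference. We do not claim that it is necessary for an individual domain. Unlike the constant in \eqref{PS}, ours is not explicit.

The proof deforms the symbol of the problem to one with constant coefficients, in finitely many steps, each confined to a small set of frequencies. A rotation of two components transfers each step to a first-order ordinary differential system, whose eigenvalues are counted by its monodromy. The rotation is borrowed from proofs of the relative index theorem \cite{GL,Bunke}, where it is used in the space variable. The use of one coordinate as time is familiar from estimates for rough metrics \cite{Smith}.

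The paper is organized as follows. Section \ref{sec:charts} divides the boundary into pieces. Section \ref{sec:count} counts negative eigenvalues of operators with rough symbols, and Section \ref{sec:ext} reduces both eigenvalue problems to such operators. Theorem \ref{main} is proved in Section \ref{sec:proof}. Section \ref{sec:ex} contains examples and bounds for Riesz means, and Theorem \ref{sharp} is proved in Section \ref{sec:sharp}.

\section{Charts and partitions of the boundary}\label{sec:charts}

Unless stated otherwise, $C$ and $c$ are positive constants depending only on $N$ and $M$. Put $r_0=r/(20M)$. For $h\le r$, the ball $\cB_h(y)$ lies in the graph over $\{|x|<h\}$ and contains the graph over $\{|x|<h/(2M)\}$. Hence $ch^N\le|\cB_h(y)|\le Ch^N$.

We treat the two spectra together. Let $X$ be either $\Omega$ or the cylinder $\Sigma\times(0,\infty)$, whose Dirichlet-to-Neumann operator is $\sqrt{-\Delta_\Sigma}$. Let $\cN(s)$ be the number of $j$ with $\sigma_j<s$ in the first case, and with $\sqrt{\lambda_j}<s$ in the second. The \emph{index} of a quadratic form, written $\ind$, is the maximal dimension of a subspace on which it is negative definite. By the min-max principle, $\cN(s)$ is the index of
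\begin{equation}\label{form}
\int_X|\nabla u|^2-s\int_\Sigma|u|^2,\qquad u\in H^1(X).
\end{equation}
In a chart, $(x,t)$ denotes the point $(x,f(x)+t)$ of $\Omega$, or the point of the cylinder at height $t$ above $(x,f(x))$. We call $(x,f(x))$ its \emph{foot}.

\begin{lemma}\label{segment}
Let $Y\in\Omega$ have coordinates $(x,t)$, with $|x|\le r/2$ and $0<t\le2r_0$. Suppose that $y'\in\Sigma$, $|Y-y'|\le2r_0$, and the segment $[Y,y')$ lies in $\Omega$. Then $y'=(x',f(x'))$ with $|x'-x|\le|Y-y'|$.
\end{lemma}

\begin{proof}
The segment stays over $\{|x|<r\}$, and its height above the graph is at most $6Mr_0<r$. This height cannot vanish before $y'$, because the graph lies in $\Sigma$. It cannot be positive at $y'$, because $y'\notin\Omega$.
\end{proof}

In particular, suppose that a point of $X$ has coordinates $(x,t)$ and $(x',t')$ in two charts, with $|x|\le r/2$ and $0<t'\le t\le2r_0$. Then the second foot lies on the first graph, over a point within distance $t$ of $x$. For the cylinder this is trivial.

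\begin{lemma}\label{partition}
There are $r_0$-separated points $y_i\in\Sigma$ and disjoint open sets $U_i\subset\cB_{2r_0}(y_i)$, covering $\Sigma$ up to a null set, with the following property. If $U_i$ is identified with its projection in the chart at $y_i$, then
\begin{equation}\label{layer0}
|\{x\in\R^N:\dist(x,\partial U_i)<h\}|\le Chr^{N-1},\qquad 0<h\le r.
\end{equation}
If $N=1$, the $U_i$ are intervals of length at least $cr$.
\end{lemma}

\begin{proof}
If $N=1$, cut $\Sigma$ into arcs of length between $r_0$ and $2r_0$, with midpoints $y_i$. Otherwise take a maximal $r_0$-separated set $\{y_i\}$. Apply the weak type maximal inequality to the image of the surface measure on $\cB_r(y_i)$ under $d(\cdot,y_i)$. It gives $r_i\in(r_0,2r_0)$ such that
\[
|\{y\in\cB_r(y_i):|d(y,y_i)-r_i|<h\}|\le Chr^{N-1}\qquad\text{for all }h>0.
\]
Let $U_i=\{y\in\cB_{r_i}(y_i):d(y,y_k)>r_k\text{ for all }k<i\}$. Its boundary lies on at most $C$ of the spheres $\{d(\cdot,y_k)=r_k\}$. This gives \eqref{layer0} for $h\le r_0$, and for larger $h$ it is trivial.
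\end{proof}

There are at most $C|\Sigma|r^{-N}$ pieces, and the balls $\cB_{r/2}(y_i)$ have bounded overlap. Put $\delta_i(x)=\dist(x,\R^N\setminus U_i)$. By the remark after Lemma \ref{segment}, the \emph{tents}
\[
\cT_i=\{(x,t):0\le t<\delta_i(x)/2\}
\]
are pairwise disjoint.

\section{Negative eigenvalues of operators with rough symbols}\label{sec:count}

Let $\T=\R^N/L\mathbb Z^N$ with $L\ge1$, and write $\langle x\rangle=(1+|x|^2)^{1/2}$. Let $K\subset\R^n$ be compact. Let $\theta:\T\to K$ and $w:\T\to[1/L,1]$ be measurable functions with
\begin{equation}\label{weight}
w(x)\le C_0\langle x-y\rangle^{N+1}w(y),\qquad|\theta(x)-\theta(y)|\le C_0\langle x-y\rangle^{N+2}w(x).
\end{equation}
All errors will be measured by
\[
I:=\int_\T w\,dx\ge L^{N-1}.
\]
In this section constants may depend on $N$, $K$, $C_0$, the symbols, and the number $\gamma$ in the statements. They never depend on $L$, $\theta$ or $w$.

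A \emph{symbol} is a smooth function $b(\theta,\xi)$, defined for $\theta$ near $K$ and $\xi\in\R^N$. Let $S$ consist of the symbols that are bounded with all derivatives, and $S_c$ of those in $S$ that vanish for large $|\xi|$. Define $\Op(b)$ by
\[
\widehat{\Op(b)\phi}(\xi)=L^{-N}\int_\T b(\theta(y),\xi)\phi(y)e^{-iy\cdot\xi}\,dy,\qquad\xi\in\tfrac{2\pi}L\mathbb Z^N .
\]
Thus $g(D)\Op(b)=\Op(gb)$ for every Fourier multiplier $g(D)$, where $D=-i\nabla$. Put $\|\phi\|_w^2=\int w|\phi|^2$. We write $R\equiv R'$ if $\|(R-R')\phi\|_{1/w}\le C\|\phi\|_w$. The two quadratic forms then differ by at most $C\|\phi\|_w^2$.

\begin{lemma}\label{calculus}
For $a,b\in S$, the operator $\Op(b)$ is bounded in each of the norms $\|\cdot\|$, $\|\cdot\|_w$, $\|\cdot\|_{1/w}$, and
\[
\Op(a)\Op(b)\equiv\Op(ab),\qquad\Op(b)^*\equiv\Op(\bar b).
\]
The constants are bounded linearly by finitely many derivatives of each symbol.
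\end{lemma}

\begin{proof}
After a cutoff and a Fourier expansion in $\theta$, it suffices to consider symbols $g(\xi)F(\theta)$. Divide $\T$ into cubes $Q$ of side between $1/2$ and $1$. Since the derivatives of $g$ are bounded, we have the standard estimate
\[
\|\one_Qg(D)\one_{Q'}\|\le C_k\langle\dist(Q,Q')\rangle^{-k}\qquad\text{for all }k,
\]
obtained by integrating by parts in $\xi$ and periodizing. Boundedness follows from \eqref{weight} and Schur's test. In $\one_Q[g(D),F(\theta)]\one_{Q'}$ we may subtract from $F(\theta)$ its value at a point of $Q$. By \eqref{weight}, this block has norm at most
\[
C_k\operatorname{Lip}(F)\,\langle\dist(Q,Q')\rangle^{-k}\big(\inf_Qw\,\inf_{Q'}w\big)^{1/2}.
\]
Hence $[g(D),F(\theta)]\equiv0$, which implies both relations.
\end{proof}

For a real symbol $p=m(\xi)+b$ with $b\in S_c$, put $T_p=m(D)+\Re\Op(b)$. We use two classes of such symbols.

We call $p$ \emph{admissible} if $p=|\xi|$ for large $|\xi|$ and $\nabla_\xi p\ne0$ on $Z_p=\{p=0\}\cap(K\times\R^N)$. We then regard $T_p$ as a form on $H^{1/2}(\T)$ and put
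\[
V(p)=(2\pi)^{-N}\int_\T|\{\xi:p(\theta(x),\xi)<0\}|\,dx .
\]

We call $q$ \emph{monotone} if, for some $k$ and some sign, $q=\pm\xi_k$ for large $|\xi|$ and $\pm\partial_{\xi_k}q>0$ everywhere. We then regard $T_q$ as a form on the finite-dimensional space
\[
\cH=\operatorname{span}\{e^{ix\cdot\xi}:|\xi_k|\le\Lambda,\ |\xi_l|\le\Lambda_0\text{ for }l\ne k\}.
\]
Here $\Lambda_0$ is a constant such that the finitely many symbols of class $S_c$ in a given argument vanish for $|\xi|\ge\Lambda_0$. The number $\Lambda\ge\Lambda_0$ is chosen last, as large as needed, and no constant depends on it. We put
\[
V(q)=\tfrac12\dim\cH+(2\pi)^{-N}\iint\big(\one_{\{q(\theta(x),\xi)<0\}}-\one_{\{\pm\xi_k<0\}}\big)\,d\xi\,dx .
\]

\begin{lemma}\label{congruence}
Let $p,p'$ be real symbols of the form $m(\xi)+b$, $b\in S_c$, or diagonal matrices of such symbols. Suppose that $p'=u^{T}pu$, where $u$ is real and $u-1\in S_c$. Then for every $\gamma\ge0$
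\[
\ind(T_{p'}+Cw)\le\ind(T_p+\gamma w).
\]
Here each component ranges over $H^{1/2}(\T)$ or $\cH$, the same on both sides.
\end{lemma}

\begin{proof}
The operator $G=1+\Op(u-1)$ maps the space into itself. Since $m(D)\Op(u-1)=\Op(m(u-1))$, Lemma \ref{calculus} gives $G^*T_pG\equiv T_{p'}$. Thus $G^*(T_p+\gamma w)G\le T_{p'}+Cw$. So $G$ maps each negative subspace for $T_{p'}+Cw$ injectively onto a negative subspace for $T_p+\gamma w$.
\end{proof}

\begin{lemma}\label{monotone}
If $q$ is monotone, $\gamma\in\R$, and $\Lambda$ is large, then
\[
|\ind(T_q+\gamma w)-V(q)|\le CI.
\]
\end{lemma}

\begin{proof}
We have $V(q)+V(-q)=\dim\cH$ and $\ind(T_q-\gamma w)+\ind(T_{-q}+\gamma w)\le\dim\cH$. It therefore suffices to prove the lower bound for $\gamma\ge0$. After a permutation and a reflection of the coordinates, we may assume $\partial_{\xi_1}q>0$. The zero set of $q$ is a graph $\xi_1=a(\theta,\xi')$, where $a$ vanishes for large $|\xi'|$, and
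\[
V(q)=\tfrac12\dim\cH+(2\pi)^{-N}\iint a(\theta(x),\xi')\,d\xi'\,dx .
\]

We first pass to a symbol linear in $\xi_1$. Fix $R>\sup|a|$ and a smooth $\psi(\xi_1)\in[0,1]$, equal to $0$ for $|\xi_1|\le4R$ and to $1$ for $|\xi_1|\ge5R$. The symbol $\tilde q=\xi_1-(1-\psi^2)a$ equals $u^2q$ with $u-1\in S_c$. Put $e=(1+2R\psi^2/\xi_1)^{1/2}$. Then $e^{\pm1}\in S$ and
\[
e^2(\xi_1-a)-\tilde q=g^2,\qquad g=\psi\,\big(2R-a(1+2R/\xi_1)\big)^{1/2}\in S .
\]
Hence
\[
e(D)(D_1-\Re\Op(a))e(D)-T_{\tilde q}\equiv\Op(g)^*\Op(g)\ge0.
\]
The multiplier $e(D)$ is a bijection of $\cH$, and $\|\phi\|_w\le C\|e(D)\phi\|_w$. Together with Lemma \ref{congruence}, this gives
\[
\ind(T_q+\gamma w)\ge\ind(T_{\tilde q}+Cw)\ge\ind(D_1-\Re\Op(a)+C'w).
\]

Let $n_\perp\le CL^{N-1}$ be the number of frequencies $\xi'$ occurring in $\cH$. Compressed to these frequencies, the last operator is $D_1-B(x_1)$ on $L^2(\R/L\mathbb Z;\mathbb C^{n_\perp})$, where $B$ is a bounded Hermitian matrix function. Comparing a Riemann sum with its integral, we find
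\[
\frac1{2\pi}\int_0^L\tr B\,dx_1=\frac{L^{1-N}}{2\pi}\sum_{\xi'}\int_\T\big(a(\theta(x),\xi')-C'w\big)dx
=V(q)-\tfrac12\dim\cH+O(I).
\]
For $0\le t\le1$, the monodromy of $y'=itBy$ is unitary, with determinant $\exp(it\int\tr B)$. Write its eigenvalues as $e^{i\alpha_l(t)}$, with $\alpha_l$ continuous and $\alpha_l(0)=0$. Then $\sum_l\alpha_l(1)=\int\tr B$, and the eigenvalues of $D_1-tB$ are $(2\pi k-\alpha_l(t))/L$, $k\in\mathbb Z$. Fix $E\in(-2\pi/L,0)$ outside the spectrum of $D_1-B$. The net number of eigenvalues that cross $E$ downwards, that is, the spectral flow \cite{APS}, equals $\frac1{2\pi}\int\tr B+O(n_\perp)$.

Let $\Pi$ be the projection onto $\cH$. As $\Lambda\to\infty$, the operator $(B-\Pi B\Pi)(D_1-B-E)^{-1}$ tends to zero in norm, because the resolvent is compact. So for large $\Lambda$ no eigenvalue meets $E$ on the segment from $D_1-B$ to $D_1-\Pi B\Pi$. By homotopy invariance, the path $D_1-t\Pi B\Pi$ has the same spectral flow as $D_1-tB$. Along this path only the eigenvalues belonging to $\cH$ move, and at $t=0$ exactly $\frac12(\dim\cH-n_\perp)$ of them lie below $E$. Hence $D_1-B$ has index at least $V(q)-CI$ on $\cH$.
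\end{proof}

An admissible symbol $p$ agrees with a monotone one near each point $(\theta_0,\xi_0)\in Z_p$. Indeed, suppose for instance that $\partial_{\xi_1}p>0$ there. Extend the germ of $p(\theta_0,\cdot,\xi_0')$ to a function $h(\xi_1)$ with $h'>0$ that equals $\xi_1$ outside a compact set. Let $\chi$ be a cutoff equal to $1$ near the first component of $\xi_0$. The function
\[
h(\xi_1)+\chi(\xi_1)\big(p(\theta,\xi)-p(\theta_0,\xi_1,\xi_0')\big)
\]
has positive $\xi_1$-derivative when $(\theta,\xi')$ is close to $(\theta_0,\xi_0')$. Interpolate between it and $\xi_1$ by a cutoff in $(\theta,\xi')$.

By compactness, we obtain real $\beta_1,\dots,\beta_k\in S_c$ and monotone $q_1,\dots,q_k$ such that
\begin{equation}\label{cover}
q_l=p\ \text{ near }\supp\beta_l,\qquad\beta_0:=1-\sum_{l\ge1}\beta_l=0\ \text{ near }Z_p .
\end{equation}

\begin{lemma}\label{window}
If $p$ is admissible and $\gamma\ge0$, then
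\[
\ind(T_p-\gamma w)-\ind(T_p+\gamma w)\le CI.
\]
\end{lemma}

\begin{proof}
The difference is the dimension of the space $Y$ spanned by the solutions of $T_p\phi=tw\phi$ with $-\gamma\le t<\gamma$. For $\phi\in Y$ we have $\|T_p\phi\|_{1/w}\le\gamma\|\phi\|_w$. Put $\phi_l=\Op(\beta_l)\phi$, so that $\phi=\sum_{l\ge0}\phi_l$. By \eqref{cover} and Lemma \ref{calculus},
\[
T_{q_l}\Op(\beta_l)\equiv\Op(\beta_l)^*T_p\quad(l\ge1),\qquad
\langle D\rangle\Op(\beta_0)\equiv\Op(\langle\xi\rangle\beta_0/p)^*T_p .
\]
Since $w\le1$, it follows that
\begin{equation}\label{quasi}
\|\langle D\rangle\phi_0\|+\sum_{l\ge1}\|T_{q_l}\phi_l\|_{1/w}\le C\|\phi\|_w .
\end{equation}

Let $\varepsilon>0$. By Lemma \ref{monotone}, the form $T_{q_l}$ has at most $C_\varepsilon I$ eigenvalues in $[-1/\varepsilon,1/\varepsilon)$ relative to $\|\cdot\|_w^2$. So $\|g\|_w\le\varepsilon\|T_{q_l}g\|_{1/w}$ on a subspace of its space $\cH$ of codimension at most $C_\varepsilon I$. Next, let $\Pi_\varepsilon$ project onto the frequencies $|\xi|\le1/\varepsilon$. The squared Hilbert--Schmidt norm of $w^{1/2}\Pi_\varepsilon$ is at most $C_\varepsilon I$, and $\|(1-\Pi_\varepsilon)g\|\le\varepsilon\|\langle D\rangle g\|$. So $\|g\|_w\le2\varepsilon\|\langle D\rangle g\|$ on a subspace of $H^1(\T)$ of codimension at most $C_\varepsilon I$.

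If $\dim Y$ exceeded the sum of these codimensions, some nonzero $\phi\in Y$ would have every $\phi_l$ in the corresponding subspace. Then \eqref{quasi} would give $\|\phi\|_w\le2C\varepsilon\|\phi\|_w$, which is false for small $\varepsilon$.
\end{proof}

For admissible $p$ put $\cE(p)=\ind T_p-V(p)$. The next proposition is the central step.

\begin{proposition}\label{homotopy}
Let $p_t$, $0\le t\le1$, be admissible symbols that depend continuously on $t$ in $C^1$ and equal $|\xi|$ outside a common ball. Then $|\cE(p_1)-\cE(p_0)|\le CI$.
\end{proposition}

\begin{proof}
Since $[0,1]$ is connected, it suffices to compare an admissible $p$ with $p+b$, where $b\in S_c$ is supported in a given ball and is sufficiently small in $C^1$. Take $\beta_l,q_l$ from \eqref{cover} and add the terms $\beta_lb$ one at a time. Let $p'$ and $p''=p'+\beta_lb$ be two consecutive symbols. Both are admissible.

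If $l=0$, then $p''=u^2p'$ with $u>0$ and $u-1\in S_c$. Thus $V(p'')=V(p')$, and Lemmas \ref{congruence} and \ref{window} give $|\cE(p'')-\cE(p')|\le CI$.

If $l\ge1$, put $q'=q_l+(p'-p)$ and $q''=q'+\beta_lb$. These symbols are monotone because $b$ is small. On a neighborhood $O$ of $\supp\beta_l$ we have $q'=p'$ and $q''=p''$. Choose a real $\alpha\in S_c$, supported in $O$ and equal to $\pi/2$ on $\supp\beta_l$, and let $u$ be the rotation of $\R^2$ through the angle $\alpha$. Then
\[
u^T\diag(p',q'')\,u=\diag(p'',q').
\]
Indeed, on $\supp\beta_l$ the rotation exchanges the two entries; on the rest of $O$ all four symbols coincide; and outside $O$ we have $u=1$, $p'=p''$ and $q'=q''$. Lemma \ref{congruence} gives
\[
\ind(T_{p''}+Cw)+\ind(T_{q'}+Cw)\le\ind T_{p'}+\ind T_{q''}.
\]
Also $V(p'')-V(p')=V(q'')-V(q')$. Lemmas \ref{monotone} and \ref{window} now yield $\cE(p'')\le\cE(p')+CI$. The reverse inequality follows by symmetry.
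\end{proof}

We now localize in space. Let $U\subsetneq\T$ be an open set such that, for all $h>0$ and $x\in\T$,
\begin{equation}\label{layer}
|\{\dist(\cdot,\partial U)<h\}|\le C_0hL^{N-1},\qquad\langle\dist(x,\partial U)\rangle^{-N-1}\le C_0w(x).
\end{equation}
If $N=1$, we assume that $\T\setminus U$ is a single point. Put $\delta(x)=\dist(x,\T\setminus U)$. Let $\ind_U$ denote the index on the functions of $H^{1/2}(\T)$ that vanish almost everywhere outside $U$.

\begin{theorem}\label{local}
Let $p$ be a real symbol, negative at $\xi=0$ and equal to a positive constant multiple of $|\xi|$ for large $|\xi|$. Suppose that on each ray from the origin $p(\theta,\cdot)$ has exactly one zero, at which its radial derivative is positive. Then for every $\gamma\in\R$
\[
\Big|\ind_U(T_p+\gamma w)-(2\pi)^{-N}\int_U|\{\xi:p(\theta(x),\xi)<0\}|\,dx\Big|\le CI .
\]
\end{theorem}

\begin{proof}
We may assume that the multiple is $1$. By \eqref{layer}, the pair $(\theta,\one_U)$, with values in $K\times\{0,1\}$, satisfies \eqref{weight}. Call the new parameter $\iota$. Fix smooth radial functions $m_0,m_1$, equal to $|\xi|$ for large $|\xi|$, such that $m_0>0$ and $m_1$ is a positive function times $|\xi|-1$. Define admissible symbols by
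\[
p^*=\begin{cases}p,&\iota=1,\\ m_0,&\iota=0,\end{cases}\qquad\qquad m^*=m_\iota .
\]
The main term in the theorem is $V(p^*)$.

These two symbols are joined by an admissible path. To see this, write the zero set of $p$ as $|\xi|=R(\theta,\xi/|\xi|)$, and let $\tau$ be a cutoff equal to $1$ on a large annulus. For $\iota=1$ use the path $\tau\,(|\xi|-(1-t)R-t)+(1-\tau)m_1$. Its endpoints have the same signs as $p$ and $m_1$, and we join them to $p$ and $m_1$ by segments. Proposition \ref{homotopy} gives $|\cE(p^*)-\cE(m^*)|\le CI$.

We claim that $|\cE(m^*)|\le CL^{N-1}$. If $N=1$, then $T_{m^*}=m_1(D)$ and the claim is clear. If $N\ge2$, put $m^*_t=t\,m^*(\iota,\xi/t)$ for $1/L\le t\le1$. The dilation $x\mapsto tx$ turns $m_t^*$ and $m_{t/2}^*$ into $tm_1^*$ and $tm^*_{1/2}$ on the torus of side $tL$, with $tU$ in place of $U$. On that torus, apply Proposition \ref{homotopy} to the field $\one_{tU}$ and the weight
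\[
\max\big\{(tL)^{-1},\langle\dist(\cdot,\partial(tU))\rangle^{-N-1}\big\}.
\]
By \eqref{layer}, the integral of this weight is at most $C(tL)^{N-1}$. Hence $|\cE(m_t^*)-\cE(m_{t/2}^*)|\le C(tL)^{N-1}$. When $1\le tL<2$, the dilated torus has bounded size and $|\cE(m_t^*)|\le C$. Summing over dyadic $t$ proves the claim. By Lemma \ref{window},
\begin{equation}\label{masked}
|\ind(T_{p^*}+\gamma w)-V(p^*)|\le CI\qquad\text{for every }\gamma .
\end{equation}

The forms $T_p$ and $T_{p^*}$ agree on functions vanishing outside $U$, so \eqref{masked} gives the upper bound for $\ind_U$.

For the lower bound, take Lipschitz functions $\chi_1,\chi_2$ of $\delta$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=0$ for $\delta\le1$ and $\chi_1=1$ for $\delta\ge2$. The difference $\chi_l(x)-\chi_l(y)$ vanishes unless $\dist(x,\partial U)\le2+|x-y|$. So the $\chi_l$ may be adjoined to $\theta$ in \eqref{weight}. We assert that
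\[
\chi_1T_{p^*}\chi_1+\chi_2T_{p^*}\chi_2\equiv T_{p^*}.
\]
For $T_{p^*}-\langle D\rangle$, whose symbol is in $S$, this is Lemma \ref{calculus}. For $\langle D\rangle$ we localize as in \cite{LY}. Off the diagonal its kernel $k(x-y)$ is $O(|x-y|^{-N-1}e^{-|x-y|/2})$. The difference of the two sides has kernel $-\frac12k(x-y)\sum_l(\chi_l(x)-\chi_l(y))^2$. This is $O\big(|x-y|^{1-N}e^{-|x-y|/4}\sqrt{w(x)w(y)}\big)$, and Schur's test applies.

Finally, $m_0>0$ and $\one_U|\chi_2|\le Cw$, so $\chi_2T_{p^*}\chi_2\ge-Cw$. Hence $\chi_1(T_p+\gamma w)\chi_1\le T_{p^*}+Cw$. Thus $\ind_U(T_p+\gamma w)\ge\ind(T_{p^*}+Cw)$, and \eqref{masked} concludes the proof.
\end{proof}

\section{Energy of almost harmonic extensions}\label{sec:ext}

We study the form \eqref{form}, with $s=1$, on a single tent. Let $\T,U,\theta,w$ be as in Theorem \ref{local}, with $K=\{\theta\in\R^N:|\theta|\le M\}$. Let $\vartheta:\T\to K$ be measurable; on $U$ it will be $\nabla f$. We assume that $\T$ is divided into congruent cubes $Q$, of side between $1/C_0$ and $1$, such that
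\begin{equation}\label{rough}
\int_Q|\vartheta-\theta|\,dx\le C_0\inf_Qw .
\end{equation}
Put $J(\theta)=(1+|\theta|^2)^{1/2}$. On $\cT=\{0\le t<\delta(x)/2\}$ define
\[
\cD(u)=\int_\cT A(\vartheta)\nabla u\cdot\nabla\bar u,\qquad\cM(u)=\int_UJ(\vartheta)|u_0|^2,\qquad\cF=\cD-\cM,
\]
where $u_0=u(\cdot,0)$, and put $[u]^2=\cD(u)+\cM(u)$. The symmetric matrix $A$ is given, for $X=\Omega$ and for the cylinder respectively, by
\[
A(\theta)\zeta\cdot\zeta=|\zeta'-\theta\zeta_{N+1}|^2+\zeta_{N+1}^2,\qquad
A(\theta)\zeta\cdot\zeta=J|\zeta|^2-J^{-1}(\theta\cdot\zeta')^2,
\]
where $\zeta=(\zeta',\zeta_{N+1})\in\R^{N+1}$. Put
\[
\ell(\theta,\xi)=\big(J^2|\xi|^2-(\theta\cdot\xi)^2\big)^{1/2},\qquad k=\ell-J .
\]
Let $\varkappa=(\ell-i\theta\cdot\xi)/J^2$ in the first case and $\varkappa=\ell/J$ in the second. In both cases the vector $\zeta=(i\xi,-\varkappa)$ satisfies
\begin{equation}\label{root}
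A\zeta\cdot\zeta=0,\qquad-(A\zeta)_{N+1}=\ell,\qquad\Re\varkappa\ge c|\xi| ,
\end{equation}
where the product is bilinear. The set $\{\xi:k<0\}$ is an ellipsoid of volume $B_NJ$. By \eqref{rough},
\begin{equation}\label{volume}
\int_U|\{\xi:k(\theta(x),\xi)<0\}|\,dx=B_N\int_UJ(\vartheta)\,dx+O(I).
\end{equation}

We use Lemma \ref{calculus} with the weight $\tilde w=\max\{w,\langle\delta\rangle^{-N-1}\}$, which also satisfies \eqref{weight}. Throughout this section $\phi$ vanishes outside $U$, so that $\|\phi\|_{\tilde w}\le C\|\phi\|_w$. Let
\[
\eta(x,t)=\min\{1,(\delta(x)/2-t-1)_+\},\qquad\eta_0=\eta(\cdot,0).
\]
Both $1-\eta$ and $\nabla\eta$ are supported in $\mathcal S=\{t\ge\delta/2-2\}$. On this set $1\le C(1+t)^{N+1}\tilde w(x)$. Hence, if $b_t\in S$ and all its derivatives are $O(e^{-ct})$, then
\begin{equation}\label{cut}
\int_{\mathcal S}(1+t)^3|\Op(b_t)\phi|^2\,dx\,dt\le C\|\phi\|_w^2 .
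\end{equation}
Likewise $\tilde w\ge c$ on the support of $1-\eta_0$.

Next let $b,b'\in S_c$, let $F$ be smooth, and put $R=F(\vartheta)\Op(b)-\Op(Fb)$. Then
\begin{equation}\label{freeze}
\|R\phi\|\le C\|\phi\|_w,\qquad|\langle R\phi,\Op(b')\phi\rangle|\le C\|\phi\|_w^2 .
\end{equation}
With $\theta$ in place of $\vartheta$, this is Lemma \ref{calculus}. The remaining terms are controlled by the inequality $\int|\vartheta-\theta|\,|\Op(b)\phi|^2\le C\|\phi\|_w^2$. To prove it, use \eqref{rough} and Sobolev's inequality on each cube, noting that the derivatives of $\Op(b)\phi$ have the same form.

Let $\tau\in C_c^\infty(\R^N\setminus\{0\})$, $0\le\tau\le1$; it will be fixed below. Define
\[
e(\cdot,t)=\Op(\tau e^{-\varkappa t})\phi,\qquad v=v(\phi)=\eta e .
\]

\begin{lemma}\label{energy}
Suppose that $[z]<\infty$ and $\eta_0z_0=(1-\tau(D))\phi+\varrho$, where $\|\varrho\|_{1/\tilde w}\le C\|\phi\|_w$. Then
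\[
\big|\cF(v)+2\Re\cF(v,z)-\Re\langle\Op((2\tau-\tau^2)k)\phi,\phi\rangle\big|\le\tfrac12[z]^2+C\|\phi\|_w^2 .
\]
\end{lemma}

\begin{proof}
We have $\nabla e=\Op(\zeta\tau e^{-\varkappa t})\phi$ and $e(\cdot,0)=\tau(D)\phi$. Put $\Phi=\Op(A\zeta\,\tau e^{-\varkappa t})\phi$. All derivatives of these symbols are $O(e^{-ct})$. By \eqref{root}, we have exactly
\[
\operatorname{div}\Phi=0,\qquad-\Phi_{N+1}(\cdot,0)=\Op(\tau\ell)\phi .
\]
By \eqref{cut} and \eqref{freeze}, $\cD(v)$ differs by $O(\|\phi\|_w^2)$ from
\[
\int_{\T\times(0,\infty)}\Phi\cdot\nabla\bar e=\langle\Op(\tau\ell)\phi,\tau(D)\phi\rangle .
\]
The same two estimates show that $A(\vartheta)\nabla v-\eta\Phi$ has $L^2$ norm at most $C\|\phi\|_w$. Moreover
\[
\int\eta\Phi\cdot\nabla\bar z=\langle\Op(\tau\ell)\phi,\eta_0z_0\rangle-\int(\nabla\eta\cdot\Phi)\bar z .
\]
Integration along vertical segments gives $\int_\cT(1+t)^{-3}|z|^2\le C[z]^2$. So by \eqref{cut} the last term is $O(\|\phi\|_w[z])$.

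For the boundary terms, \eqref{freeze} gives
\begin{align*}
\cM(v)&=\langle\Op(\tau J)\phi,\tau(D)\phi\rangle+O(\|\phi\|_w^2),\\
\cM(v,z)&=\langle\Op(\tau J)\phi,\eta_0z_0\rangle+O(\|\phi\|_w[z]).
\end{align*}
Altogether,
\[
\cF(v)+2\Re\cF(v,z)=\Re\langle\Op(\tau k)\phi,\tau(D)\phi+2\eta_0z_0\rangle+O(\|\phi\|_w^2+\|\phi\|_w[z]).
\]
Now insert the expression for $\eta_0z_0$. The term with $\varrho$ is $O(\|\phi\|_w^2)$.
\end{proof}

We now fix the symbols. The trace theorem, applied to $(1-t)_+\eta z$, gives $c_1>0$ such that
\begin{equation}\label{trace}
\tfrac14[z]^2\ge c_1\|\langle D\rangle^{1/2}(\eta_0z_0)\|^2 .
\end{equation}
Let $C_1=2(1+M)$ and $C_2=3\max_K\|A\|$. Choose a smooth positive function $g\ge|\xi|$, equal to $|\xi|$ for large $|\xi|$, with $C_2g(0)<1/2$. Choose smooth functions $m_\pm(\xi)$, each negative at the origin and a positive multiple of $|\xi|$ for large $|\xi|$, such that
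\[
m_-\le\tfrac12c_1\langle\xi\rangle-2C_1,\qquad m_+\ge C_2g-\tfrac12 .
\]
Finally take $\tau=1$ on an annulus so large that $k$, $m_-$ and $m_+$ have the same strict sign outside its interior. The symbols
\[
p_\pm=(2\tau-\tau^2)k+(1-\tau)^2m_\pm
\]
then satisfy the hypotheses of Theorem \ref{local}, and $\{p_\pm<0\}=\{k<0\}$. They depend only on $N$ and $M$.

\begin{proposition}\label{tent}
\begin{enumerate}[i)]
\item There is a space of functions supported in $\{t\le\delta/2-1\}$, of dimension at least $(2\pi)^{-N}B_N\int_UJ(\vartheta)\,dx-CI$, on which $\cF$ is negative definite.
\item Let $[u]<\infty$, and put $\phi=\eta_0u_0$, $v=v(\phi)$, $z=u-v$. Then
\[
\cF(v)+2\Re\cF(v,z)+\tfrac34[z]^2-2\int_UJ(\vartheta)|\eta_0z_0|^2\ge\langle T_{p_-}\phi,\phi\rangle-C\|\phi\|_w^2 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\phi'=(1-\tau(D))\phi$.

i) Given $\phi\in H^{1/2}(\T)$ vanishing outside $U$, put $y=e^{-tg(D)}\phi'$ and $z=\eta y$. Lemma \ref{energy} applies with $\varrho=(\eta_0^2-1)\phi'$. Since $\int|\nabla y|^2\le\langle g(D)\phi',\phi'\rangle$, estimate \eqref{cut} gives
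\[
\tfrac32\cD(z)\le C_2\langle g(D)\phi',\phi'\rangle+C\|\phi\|_w^2 .
\]
Also $\cM(z)\ge\|\phi'\|^2-C\|\phi\|_w^2$. As $\cF(z)+\frac12[z]^2=\frac32\cD(z)-\frac12\cM(z)$, we obtain
\[
\cF(v+z)\le\langle T_{p_+}\phi,\phi\rangle+C\|\phi\|_w^2 .
\]
Apply Theorem \ref{local} and \eqref{volume}.

ii) Now $\eta_0z_0=\phi'+\varrho$ with $\varrho=(1-\eta_0^2)\tau(D)\phi$, and $\|\varrho\|_{1/\tilde w}+\|\varrho\|_{H^1}\le C\|\phi\|_w$. By \eqref{trace},
\[
\tfrac14[z]^2-2\int_UJ(\vartheta)|\eta_0z_0|^2\ge\langle m_-(D)\phi',\phi'\rangle-C\|\phi\|_w^2 .
\]
Add the lower bound of Lemma \ref{energy}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Put $W(s)=(2\pi)^{-N}B_N|\Sigma|s^N$, so that $W(\mu_j)=j$. We first estimate the two counting functions.

\begin{theorem}\label{counting}
For both choices of $X$ and all $s\ge C/r$,
\[
|\cN(s)-W(s)|\le C\,W(s)\Big(\frac1{sr}+\omega\Big(\frac1{2s}\Big)\Big).
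\]
\end{theorem}

\begin{proof}
Dilate $X$ and the pieces of Lemma \ref{partition} by the factor $s$. The form \eqref{form} becomes $\cF=\cD-\cM$, where $\cD$ and $\cM$ now denote the integrals over the whole dilated space and its boundary.

\emph{Choice of the weights.} Fix a dilated piece $U=U_i$. If $N\ge2$, regard it as a subset of the torus of side $L=sr$. If $N=1$, form the torus by identifying its endpoints. Put $\vartheta=\nabla f$ on $U$ and $\vartheta=0$ elsewhere. Divide $\T$ into congruent cubes $Q$, with centers $x_Q$, of side comparable to $1$. Take them so small that the union $Q^*$ of the cubes touching $Q$ has diameter less than $1/(4M)$. On each $Q$ let $\theta$ be the average of $\vartheta$. Put $o_Q=1$ if $\dist(Q,\partial U)\le1$, and otherwise
\[
o_Q=\fint_{Q^*}\fint_{Q^*}|\vartheta(x)-\vartheta(y)|\,dx\,dy .
\]
Define
\[
w(x)=\min\Big\{1,\ \frac1L+\sum_Qo_Q\langle x-x_Q\rangle^{-N-1}\Big\}.
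\]
The values of $\theta$ on touching cubes $Q,Q'$ differ by at most $Co_Q$. Joining $x$ to $y$ by a chain of at most $C\langle x-y\rangle$ cubes, we obtain the second inequality in \eqref{weight}. The first one, as well as \eqref{layer} and \eqref{rough}, follows from the definition and \eqref{layer0}. Here $C_0$ depends only on $N$ and $M$.

On the graph we have $|\nabla f(x)-\nabla f(x')|\le C|\nu-\nu'|$, where $\nu,\nu'$ are the corresponding normals. So $I_i=\int w$ satisfies
\begin{equation}\label{Ii}
I_i\le C(sr)^{N-1}+C\iint_{U_i\times U_i,\ d(y,y')<1/2}|\nu(y)-\nu(y')|\,dy\,dy' .
\end{equation}
Summing and undoing the dilation gives
\[
\sum_iI_i\le CW(s)\Big(\frac1{sr}+\omega\Big(\frac1{2s}\Big)\Big).
\]

\emph{Lower bound.} The tents are disjoint, so Proposition \ref{tent} i) gives $\cN(s)\ge W(s)-C\sum_iI_i$.

\emph{Upper bound.} Given $u\in H^1(X)$, form $\phi_i$ and $v_i$ on each tent as in Proposition \ref{tent} ii), and put $z=u-\sum_iv_i$. Then
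\[
\cF(u)=\sum_i\big(\cF(v_i)+2\Re\cF(v_i,z)\big)+\tfrac34\big(\cD(z)+\cM(z)\big)+\tfrac14\cD(z)-\tfrac74\cM(z).
\]
Let $Z$ be the union of the sets $\{x\in U_i:\delta_i(x)<4\}$. Almost everywhere outside $Z$, one of the functions $\eta_0$ equals $1$. Hence
\begin{equation}\label{global}
\cF(u)\ge\sum_i\big(\langle T_{p_-}\phi_i,\phi_i\rangle-C\|\phi_i\|_{w_i}^2\big)+\tfrac14\cD(z)-2\int_Z|z|^2 .
\end{equation}

In each chart, cover the corresponding part of $Z$ by cubes $Q$ from a grid of side $a\le1$. By \eqref{layer0}, at most $C_a(sr)^{N-1}$ cubes are needed. If $z$ has mean zero on $Q\times\{0\}$, then
\[
\int_Q|z_0|^2\le Ca\int_{Q\times(0,a)}|\nabla z|^2 .
\]
If boxes $Q\times(0,a)$ from two charts meet, then by Lemma \ref{segment} the centers of the charts are at distance at most $5sr_0$. So the boxes have overlap bounded independently of $a$. Fix $a=a(N,M)$ small. Then the last two terms of \eqref{global} have a nonnegative sum whenever all these means vanish. This imposes at most $C\sum_iI_i$ linear conditions on $u$. Therefore
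\[
\cN(s)\le\sum_i\ind_{U_i}(T_{p_-}-Cw_i)+C\sum_iI_i\le W(s)+C\sum_iI_i,
\]
by Theorem \ref{local} and \eqref{volume}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $s_j$ denote either $\sigma_j$ or $\sqrt{\lambda_j}$. We start with a crude bound. For $h\le cr$, take a maximal $10Mh$-separated subset of $\Sigma$; it has at least $c|\Sigma|h^{-N}$ points. In the chart at each point consider the function $(1-|(x,t)|/h)_+$. These functions have disjoint supports by Lemma \ref{segment}, and Rayleigh quotients at most $C/h$. Since $|\Sigma|\ge cr^N$, we obtain
\begin{equation}\label{crude}
s_j\le C(\mu_j+1/r).
\end{equation}

Put $\varepsilon=1/(\mu_jr)+\omega(1/\mu_j)$. If $\varepsilon$ exceeds a small constant, then \eqref{crude} gives $|s_j-\mu_j|\le C\varepsilon\mu_j$.

Otherwise $\mu_jr$ is large. For $\mu_j/2\le s\le2\mu_j$ we have $\omega(1/(2s))\le C\omega(1/\mu_j)$, because the smaller ball has comparable measure. So Theorem \ref{counting} gives $|\cN(s)-W(s)|\le C\varepsilon j$ in this range. For a suitable constant $C'$ it follows that
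\[
\cN\big(\mu_j(1-C'\varepsilon)\big)\le j<\cN\big(\mu_j(1+C'\varepsilon)\big),
\]
whence $|s_j-\mu_j|\le C'\varepsilon\mu_j$. This proves \eqref{main1}.

Finally let $\nu$ be of bounded variation, and let $h\le r_0$. In the chart at $y_i$, for $|x'|\le h$,
\[
\int_{U_i}|\nu(x+x')-\nu(x)|\,dx\le Ch\,|D\nu|(\cB_{r/2}(y_i)).
\]
Averaging in $x'$ and summing in $i$ gives
\begin{equation}\label{BV}
\omega(h)\le Ch\,|D\nu|(\Sigma)/|\Sigma|,\qquad h\le r_0.
\end{equation}
For $h\ge r_0$ we have $\omega(h)\le2\le Ch/r$. This proves \eqref{main2}.
\end{proof}

\section{Examples: smooth domains, convex domains and polyhedra}\label{sec:ex}

\subsection{Domains of class $C^2$ and $C^{1,\alpha}$}

Let $\Sigma$ be of class $C^2$, and put $K_\infty=\max|\kappa_i|$. Near each point, $\Sigma$ is a graph of slope at most $1$ over a tangent ball of radius $c_N/K_\infty$. Each point of this graph is touched from inside by a ball of radius $\bar h$, which contains the vertical segment of length $\bar h$ above the point. So $\Omega$ has character $(1,r)$ with $r=\min\{\bar h,c_N/K_\infty\}$. For this $r$, or any larger one for which the character is $(1,r)$, Theorem \ref{main} gives
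\[
|\sigma_j-\sqrt{\lambda_j}|\le C_N\Big(\frac1r+\fint_\Sigma\sum_{i=1}^N|\kappa_i|\Big).
\]
This implies \eqref{PS} up to a dimensional factor.

If $\Sigma$ is only of class $C^{1,\alpha}$, $0<\alpha<1$, then \eqref{main1} gives $\sigma_j-\sqrt{\lambda_j}=O(j^{(1-\alpha)/N})$. We do not claim that this rate is optimal within the H\"older class, since the domains of Theorem \ref{sharp} are not $C^1$.

\subsection{Convex domains and polyhedra}

Let $\Omega$ be convex and lie between concentric balls of radii $\rho<R$. Take the axis of each chart through the common center. This shows that $\Omega$ has character $(CR/\rho,\rho/2)$, with convex functions $f$. For such $f$, the measure $D^2f$ has mass at most $CMr^{N-1}$ on $\{|x|<r/2\}$. Hence
\[
|\sigma_j-\sqrt{\lambda_j}|\le C(N,R/\rho)\,\rho^{-1}.
\]
For instance, the bound is uniform when the edges of a cube are rounded more and more tightly, while the right-hand side of \eqref{PS} tends to infinity.

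For a Lipschitz polyhedron, convex or not, $|D\nu|(\Sigma)$ is the sum over the faces of dimension $N-1$ of their measure times the jump of $\nu$. So \eqref{main2} applies.

\subsection{Riesz means}

The bound of \cite{PS} for Riesz means of order two extends as follows.

\begin{corollary}
Let $\Sigma$ have finite total curvature, and put $a=C(1/r+|D\nu|(\Sigma)/|\Sigma|)$, with $C=C(N,M)$ large. Then for all $\gamma>0$ and $z\ge0$
\[
(z-a)_+^{N+\gamma}\le\frac{(2\pi)^N\,\Gamma(N+\gamma+1)}{B_N|\Sigma|\,\Gamma(N+1)\Gamma(\gamma+1)}\sum_{j=0}^\infty(z-\sigma_j)_+^\gamma\le(z+a)^{N+\gamma}.
\]
\end{corollary}

\begin{proof}
By \eqref{main2} and the inequality $W(C/r)\ge1$, we have $W((s-a)_+)\le\cN(s)\le W(s+a)$. Integrate against $\gamma(z-s)_+^{\gamma-1}\,ds$.
\end{proof}

\section{Proof of Theorem \ref{sharp}}\label{sec:sharp}

We fold the conical roof of a convex domain into thin teeth. Folding preserves the intrinsic metric, while thin parts of a domain carry many low Steklov eigenvalues, a well-known effect \cite{GP}.

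\begin{proof}[Proof of Theorem \ref{sharp}]
Let $M$ be a large number depending only on $N$, to be fixed below. Choose $h_k\downarrow0$ with $2h_1\le\varpi(h_1)\le1/16$ and
\begin{equation}\label{lacunary}
\varpi(h_{k+1})\le\tfrac12\varpi(h_k),\qquad\frac{\varpi(h_{k+1})}{h_{k+1}}\ge(k+1)\frac{\varpi(h_k)}{h_k}.
\end{equation}
Let $l_k\in[\varpi(h_k),2\varpi(h_k)]$ be an integer multiple of $2h_k/M$. Put $\rho_1=1/2$ and $\rho_{k+1}=\rho_k-l_k$. Then $\rho_k\downarrow\rho_\infty\ge1/4$.

Define a Lipschitz function $F$ on $[0,1]$ as follows. Let $F(1)=0$, and $F'=-M$ outside $[\rho_\infty,\rho_1]$. On $[\rho_{k+1},\rho_k]$ let $F'$ alternate between $M$ and $-M$, starting with $M$, on intervals of length $h_k/M$. Set
\[
\Omega=\{|x|<1,\ -1<x_{N+1}<F(|x|)\}.
\]
This is a Lipschitz domain. The $k$-th band of its roof consists of $Ml_k/(2h_k)$ annular teeth, each of height $h_k$ and width $2h_k/M$, standing on the level $x_{N+1}=M/2$. Below, $C$ and $c$ may depend on $\Omega$ but not on $k$, while $C_N$ and $c_N$ depend only on $N$.

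\emph{The Laplacian eigenvalues.} In the coordinate $x$, the metric of the roof depends only on $F'^2=M^2$. So $\Sigma$ is isometric to the boundary of the convex domain obtained from $F_0(\rho)=M(1-\rho)$. By Section \ref{sec:ex} and \eqref{main2},
\begin{equation}\label{lap}
\sqrt{\lambda_j}=\mu_j+O(1).
\end{equation}

\emph{The oscillation.} Under this isometry, $\nu$ is the sum of the normal of the convex domain and of terms supported in the bands. The $k$-th term has $L^1$ norm at most $Cl_k$ and variation at most $Cl_k/h_k$. By the argument for \eqref{BV}, for small $h$,
\[
\omega(h)\le Ch+C\sum_k\varpi(h_k)\min\{1,h/h_k\}\le C\varpi(h).
\]
The last step uses \eqref{lacunary} and the monotonicity of $\varpi(h)$ and $\varpi(h)/h$. For the remaining $h$ the bound is trivial.

\emph{Test functions away from the small teeth.} Let $k$ be large and $s=1/h_k$. Let $G$ be the part of the roof over $\rho_\infty\le|x|\le\rho_k$, so that $|G|\le C_NMl_k$. Replace the pieces $U_i$ by $U_i\setminus G$; if $N=1$, partition the two arcs of $\Sigma\setminus G$ instead. Since $\partial G$ consists of two round spheres, \eqref{layer0} holds uniformly in $k$.

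Outside $G$, the normal agrees with a field of variation at most
\[
C+C\sum_{i<k}l_i/h_i\le Ck^{-1}s\,\varpi(h_k).
\]
Proposition \ref{tent} i) and \eqref{Ii} therefore give a negative subspace for \eqref{form} of dimension at least
\begin{equation}\label{outside}
W(s)-C_NMl_ks^N-Ck^{-1}s^N\varpi(h_k).
\end{equation}
Its elements vanish in the teeth of the $k$-th band. Indeed, a point $(x,t)$ of their support has $\delta_i(x)\ge2h_k$, whereas every point of such a tooth is joined to $G$, inside $\Omega$, by a vertical segment of length at most $h_k$. By Lemma \ref{segment}, no point has both properties.

\emph{Test functions in the teeth.} Map a tooth of the $k$-th band to the $N$-dimensional cylinder $\mathbb S^{N-1}\times(M/2,M/2+h_k)$ by $(x,x_{N+1})\mapsto(x/|x|,x_{N+1})$. For $a\le h_k/4$, this cylinder contains at least $c_Nh_ka^{-N}$ disjoint closed balls of radius $a$. For each ball, pull back the function $(1-a^{-1}\dist(\cdot,\text{center}))_+$ to the tooth, and extend it by zero. The result vanishes near the base of the tooth, so it belongs to $H^1(\Omega)$. Its energy is at most $C_Na^{N-2}h_k/M$, and the integral of its square over $\Sigma$ is at least $c_Na^N$.

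Take $a=C_Nh_k/\sqrt M$ with $C_N$ large; this is at most $h_k/4$ when $M$ is large. Then \eqref{form} is negative on each of these functions. Counting all the teeth of the band, we obtain at least $c_NM^{1+N/2}l_ks^N$ such functions with disjoint supports.

\emph{Conclusion.} Fix $M$ so large that $c_NM^{1+N/2}\ge C_NM+2$, with $C_N$ as in \eqref{outside}. Adding the two families, we find for large $k$
\[
\#\{j:\sigma_j<s\}\ge W(s)+s^N\varpi(h_k).
\]
Let $j$ be the largest integer less than the right-hand side. Then $\sigma_j<s$. Since $s^N\varpi(h_k)\to\infty$ and $\varpi(h_k)\to0$, we also have $s(1+c\,\varpi(h_k))\le\mu_j\le2s$. By \eqref{lap}, for large $k$,
\[
\sqrt{\lambda_j}-\sigma_j\ge c\,s\,\varpi(1/s)-C\ge c'\mu_j\,\varpi(1/\mu_j).
\]
The right-hand side tends to infinity with $k$, and the theorem follows.
\end{proof}

\end{document}
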